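\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\dd}{\,\mathrm{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Weak reverse H\"older inequalities in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the gain of integrability in Gehring's lemma is independent of the dimension. This holds for weak and ordinary reverse H\"older inequalities over the balls of every norm on $\R^n$, and so do the corresponding statements for weak $A_\infty$ weights and for the exponential rate in the John--Nirenberg inequality. The proof replaces covering theorems by almost orthogonality. We also show that the multiplicative constants cannot be made uniform. For Euclidean balls the best constant in Gehring's lemma grows like a power of $n$, and the best John--Nirenberg constant has the exact order $\log n/\log\log n$.
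\end{abstract}

\maketitle

\section{Introduction}
Let $\R^n$ be equipped with an arbitrary norm and the Lebesgue measure, and let $\Omega\subset\R^n$ be open. We study nonnegative functions $w\in L^1_{\rm loc}(\Omega)$ for which there are $1<p<\infty$, $K\ge1$ and $\sigma\ge1$ such that
\begin{equation}\label{wrh}
\left(\fint_B w^p\dd x\right)^{\frac1p}\le K\fint_{\sigma B}w\dd x
\end{equation}
for every ball $B$ with $\sigma B\Subset\Omega$. When $\sigma=1$, this is the reverse H\"older inequality
\begin{equation}\label{rh}
\left(\fint_B w^p\dd x\right)^{\frac1p}\le K\fint_{B}w\dd x
\end{equation}
of the Muckenhoupt theory. When $\sigma>1$, it is the weak reverse H\"older inequality that comes from energy estimates for elliptic equations. Both owe their usefulness to the lemma of Gehring \cite{Ge}, extended to the weak case by Meyers and Elcrat \cite{ME} and Giaquinta and Modica \cite{GM}, according to which $w\in L^q_{\rm loc}(\Omega)$ for some $q>p$. The usual proofs select disjoint balls or cubes and pay for this with the doubling constant $2^n$. The resulting gain $q-p$ is exponentially small in $n$. We ask whether this loss is real.

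Gehring's lemma is valid on metric spaces with a doubling measure \cite[Theorem 3.22]{BB}. In that setting Kinnunen, Kurki and Mudarra \cite{KKM}, building on \cite{AHT,Sp}, characterize \eqref{wrh} by a list of weak $A_\infty$ conditions; see also \cite{Pr}. Their estimates depend on the doubling constant, and they point out that their qualitative condition degenerates as the dimension grows. The exponents for $A_\infty$ weights in \cite{HPR} depend on the dimension as well. Dimension-free exponents are available when \eqref{rh} is assumed on all rectangles parallel to the axes, see Kinnunen \cite{Ki} and Luque, P\'erez and Rela \cite{LPR}, but this hypothesis is tied to a product structure. The parallel question for the John--Nirenberg inequality \cite{JN} on cubes is discussed by Cwikel, Sagher and Shvartsman \cite{CSS}. Wik \cite{Wi} obtained an exponential rate of order $n^{-1/2}$ for cubes, and Slavin and Zatitskii \cite{SZ} obtained the same order for Euclidean balls. We know of no earlier dimension-free exponent for Euclidean balls, for a general norm, or for the weak inequality.

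Our main result (Theorem \ref{thm:main}) shows that the loss is an artifact of the proof. Inequality \eqref{wrh} implies a weak reverse H\"older inequality with the exponent
\[
q=p+c_0\,2^{-p-2p'}K^{-5p-10p'},
\]
where $c_0>0$ is an absolute constant. Thus $q$ depends on neither the dimension, the norm, nor $\sigma$. In the same way, the integrability exponent of a weak $A_\infty$ weight depends only on its $A_\infty$ modulus, and the exponential rate in the John--Nirenberg inequality is an absolute constant. Example \ref{ex:tree} shows that this is a special feature of normed spaces: on general doubling spaces the gain $q-p$ may be as small as a negative power of the doubling constant.

The main tool is a dimension-free Carleson embedding for iterated ball averages, proved in Section \ref{sec:cover}. It does the work of the Vitali covering lemma. Reverse H\"older inequalities pass to a fixed number of iterated averages with no dimensional loss, and five iterations give enough decay on the Fourier side for a $TT^*$ argument. The multiplier bounds are those of Bourgain \cite{Bo}, which underlie the dimension-free maximal inequalities in \cite{Bo,Ca}. The idea of controlling an overlap in $L^2$, rather than pointwise, goes back to C\'ordoba and Fefferman \cite{CF}.

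The multiplicative constants in Theorem \ref{thm:main} depend on $n$, and Section \ref{sec:euclid} shows that they must. For Euclidean balls and inequality \eqref{rh}, the best constant in Gehring's lemma lies between two positive powers of $n$. For Euclidean balls we also prove that the least number $J_n$ such that
\begin{equation}\label{jn}
\fint_B\exp\left(\frac{|f-f_B|}{J_n}\right)\dd x\le2
\end{equation}
for all balls $B$ and all $f$ with $\|f\|_{\BMO(\R^n)}\le1$ is comparable to $\log n/\log\log n$. In particular, the John--Nirenberg inequality for Euclidean balls has no fully dimension-free form.

\section{Preliminaries}

The open ball of the given norm with center $x$ and radius $r$ is $B(x,r)$, and $aB(x,r)=B(x,ar)$. For $V\subset\R^n$ we put $V^t=\bigcup_{x\in V}B(x,t)$, and $V\Subset\Omega$ means that $V$ has compact closure in $\Omega$. We write $|E|$ for the Lebesgue measure, $f_E=\fint_Ef\dd x$ for the average and $p'=p/(p-1)$. A weight is a nonnegative locally integrable function. The letters $C$ and $c$ denote positive absolute constants unless parameters are displayed. In particular they do not depend on $n$ or on the norm.

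A modulus is a nondecreasing function $\phi\colon[0,1]\to[0,\infty)$ with $\phi(0^+)=0$. A weight $w$ satisfies the weak $A_\infty$ condition with modulus $\phi$ if
\begin{equation}\label{wainf}
\frac1{|B|}\int_Fw\dd x\le\phi\left(\frac{|F|}{|B|}\right)w_{\sigma B}
\end{equation}
for every ball $B$ with $\sigma B\Subset\Omega$ and every measurable $F\subset B$. This is condition (h) of \cite[Theorem 3.1]{KKM}, normalized by averages as in \eqref{wrh}. For a real-valued $f\in L^1_{\rm loc}(\Omega)$ we set
\[
\|f\|_{\BMO(\Omega)}=\sup_{B\Subset\Omega}\fint_B|f-f_B|\dd x.
\]

Let $A_rf(x)=f_{B(x,r)}$. These operators are self-adjoint and commute with each other. The power $A_r^k$ is convolution with an even probability density that vanishes outside $B(0,kr)$, is bounded by $|B(0,r)|^{-1}$, and is continuous when $k\ge2$. We shall work with
\[
S_rf=\max\{A_r^4f,A_r^5f\}.
\]
If $f$ is integrable on $B(y,5R)$, then $r\mapsto S_rf(y)$ is continuous on $(0,R]$. If $y$ is also a Lebesgue point of $f$, then $S_rf(y)\to f(y)$ as $r\to0$.

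The first lemma transfers our hypotheses from balls to iterated averages.

\begin{lemma}\label{lem:iter}
Let $T=A_{r_1}\cdots A_{r_k}$ and $\widetilde T=A_{\sigma r_1}\cdots A_{\sigma r_k}$, and assume that $B(y,\sigma(r_1+\dots+r_k))\Subset\Omega$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item If $w$ satisfies \eqref{wrh}, then $T(w^p)(y)^{1/p}\le K^k\,\widetilde Tw(y)$.
\item If $w$ satisfies \eqref{wainf}, then $T(w\chi_E)(y)\le\phi_k(T\chi_E(y))\,\widetilde Tw(y)$ for every measurable set $E$, where the modulus $\phi_k$ depends only on $\phi$ and $k$.
\item If $\|f\|_{\BMO(\Omega)}\le1$, then $T(|f-Tf(y)|)(y)\le k$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=1$ being the hypothesis. Write $r=r_1$, $T=A_rT'$ and $\widetilde T=A_{\sigma r}\widetilde T'$. The function $u=\widetilde T'w$ is an average of translates of $w$. By Minkowski's integral inequality, it inherits \eqref{wrh} or \eqref{wainf} on the ball $B(y,r)$, with the same $K$ or $\phi$.

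(i) We have $T(w^p)(y)\le K^{(k-1)p}A_r(u^p)(y)\le K^{kp}A_{\sigma r}u(y)^p$.

(ii) Let $t=T\chi_E(y)$ and $F=B(y,r)\cap\{T'\chi_E>\sqrt t\}$, so that $|F|\le\sqrt t\,|B(y,r)|$. Then
\begin{align*}
T(w\chi_E)(y)&\le\phi_{k-1}(1)A_r(u\chi_F)(y)+\phi_{k-1}(\sqrt t)A_ru(y)\\
&\le\bigl(\phi_{k-1}(1)\phi(\sqrt t)+\phi_{k-1}(\sqrt t)\phi(1)\bigr)A_{\sigma r}u(y).
\end{align*}

(iii) The function $v=T'f$ has mean oscillation at most one on $B(y,r)$. For $z\in B(y,r)$ we have $T'(|f-Tf(y)|)(z)\le k-1+|v(z)-A_rv(y)|$. Now average over $z$.
\end{proof}

The operator $A_r$ has the real Fourier multiplier $m_r(\xi)=\fint_{B(0,1)}e^{-2\pi i r x\cdot\xi}\dd x$. We put $\dot m_r=r\,\partial_rm_r$. The following bounds are due to Bourgain \cite{Bo}, and we include the short proof.

\begin{lemma}\label{lem:fourier}
Let $R>0$ and $r_k=2^{-k}R$. For every $\xi\ne0$ and all $r,s>0$,
\[
\int_0^\infty|m_t\dot m_t|^2\frac{\dd t}t\le C,\qquad
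\sum_{k=0}^\infty|m_{r_k}(1-m_{r_k})|^2\le C,\qquad
|m_r(1-m_s^5)|\le C\,\frac sr.
\]
\end{lemma}
\begin{proof}
It is enough to find $\tau=\tau(\xi)>0$ such that
\begin{equation}\label{bourgain}
|m_r|\le\min\{1,(r\tau)^{-1}\}\quad\text{and}\quad|1-m_r|+|\dot m_r|\le C\min\{1,r\tau\}
\end{equation}
for all $r>0$. Let $\varphi$ be the density of $x\cdot\xi$ when $x$ is uniformly distributed in $B(0,1)$. By the Brunn--Minkowski inequality, $\varphi$ is even and log-concave. Put $\tau=1/\varphi(0)$. Since $\tau\varphi(\tau)\le\int_0^\infty\varphi=\frac12$, log-concavity gives $\varphi(t)\le\varphi(0)2^{-t/\tau}$ for $t\ge\tau$. Hence $\int|t|\varphi(t)\dd t\le C\tau$. From $m_r=\int\cos(2\pi rt)\varphi(t)\dd t$ we obtain $|1-m_r|+|\dot m_r|\le Cr\tau$.

Being even and nonincreasing on $[0,\infty)$, the density $\varphi$ is an average of the uniform densities on $(-\ell,\ell)$ with respect to a probability measure $P$, and $\int(2\ell)^{-1}\dd P(\ell)\le\varphi(0)$. Thus
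\[
m_r=\int\frac{\sin(2\pi r\ell)}{2\pi r\ell}\dd P(\ell).
\]
This gives $|m_r|\le(\pi r\tau)^{-1}$ and $|\dot m_r|\le2$, and \eqref{bourgain} follows.
\end{proof}

\section{Self-improvement of weak reverse H\"older inequalities}\label{sec:main}

We now state the main theorem.

\begin{theorem}\label{thm:main}
Let $\R^n$ be equipped with any norm, let $\Omega\subset\R^n$ be open and let $\sigma\ge1$. There are absolute constants $c_0,c_1>0$ for which the following assertions hold.
\begin{enumerate}[label=\normalfont(\alph*)]
\item\label{main-a} {\normalfont(Gehring's lemma)} Let $w$ satisfy \eqref{wrh}, and let $q=p+c_0\,2^{-p-2p'}K^{-5p-10p'}$. For every ball $B$ with $2B\Subset\Omega$,
\[
\left(\fint_Bw^q\dd x\right)^{\frac1q}\le C(n,p,K,\sigma)\fint_{2B}w\dd x.
\]
\item\label{main-b} {\normalfont(Weak $A_\infty$)} Let $w$ satisfy \eqref{wainf}. There is $q>1$, depending only on $\phi$, such that for every ball $B$ with $2B\Subset\Omega$,
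\[
\left(\fint_Bw^q\dd x\right)^{\frac1q}\le C(n,\phi,\sigma)\fint_{2B}w\dd x.
\]
\item\label{main-c} {\normalfont(John--Nirenberg inequality)} Let $\|f\|_{\BMO(\Omega)}\le1$. For every ball $B$ with $2B\Subset\Omega$ and every $\lambda>0$,
\[
|B\cap\{|f-f_B|>\lambda\}|\le C(n)e^{-c_1\lambda}|B|.
\]
\item\label{main-d} {\normalfont(Periodic weights)} If, in \ref{main-a}, $\Omega=\R^n$ and $w$ is periodic with respect to a lattice with fundamental cell $Q$, then
\[
\left(\fint_Qw^q\dd x\right)^{\frac1q}\le4K\fint_Qw\dd x.
\]
\end{enumerate}
\end{theorem}

All four assertions rest on the next proposition, which is proved in Section \ref{sec:cover}. Its point is that the constant is absolute. A covering argument would give a constant exponential in $n$.

\begin{propo}\label{prop:cover}
Let $f\in L^1(\R^n)$ be nonnegative and vanish outside a measurable set $Y$. Let $\rho\colon Y\to(0,R]$ and $E\subset\R^n$ be measurable, and let $\Lambda,\theta>0$. Assume that for every $y\in Y$,
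\[
S_rf(y)\le\Lambda\quad\text{for }\rho(y)\le r\le R,\qquad\text{and}\qquad S_{\rho(y)}\chi_E(y)\ge\theta.
\]
Then $\int_Yf\dd x\le C\theta^{-2}\Lambda|E|$.
\end{propo}

The remainder of this section derives Theorem \ref{thm:main} from this. We begin with the choice of $\rho$.

\begin{lemma}\label{lem:stop}
Let $f\in L^1_{\rm loc}(\Omega)$ be real-valued, and let $V$ be measurable with $V^{5\sigma R}\Subset\Omega$. Assume that
\begin{equation}\label{top}
S_rf(y)\le\lambda\quad\text{for all }y\in V\text{ and }R\le r\le\sigma R.
\end{equation}
Let $Y$ be the set of Lebesgue points of $f$ in $V\cap\{f>\lambda\}$. There is a measurable $\rho\colon Y\to(0,R]$ such that $S_{\rho(y)}f(y)=\lambda$ and $S_rf(y)\le\lambda$ for $\rho(y)\le r\le\sigma R$.
\end{lemma}
\begin{proof}
Take $\rho(y)=\sup\{r\le R:S_rf(y)>\lambda\}$. The set contains all small $r$, and the claimed properties follow from \eqref{top} and continuity in $r$. The supremum may be taken over rational $r$, so $\rho$ is measurable.
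\end{proof}

\begin{propo}\label{prop:level}
Let $w$ satisfy \eqref{wrh}, or let $w$ satisfy \eqref{wainf} and put $p=1$. Let $V$ be measurable with $V^{5\sigma R}\Subset\Omega$, and assume that \eqref{top} holds for $w$ with some $\lambda>0$. Then
\begin{equation}\label{level}
\int_{V\cap\{w>\lambda\}}w^p\dd x\le H\lambda^p\,\bigl|V^{5R}\cap\{w>\lambda/2\}\bigr|,
\end{equation}
where $H=C4^{p'}K^{5p+10p'}$ in the first case and $H=H(\phi)$ in the second.
\end{propo}
\begin{proof}
Take $Y$ and $\rho$ from Lemma \ref{lem:stop}, and let $E=V^{5R}\cap\{w>\lambda/2\}$. Fix $y\in Y$, write $\rho=\rho(y)$, and choose $k\in\{4,5\}$ with $A_\rho^kw(y)=\lambda$. Since the kernel of $A_\rho^k$ vanishes outside $B(0,5R)$, we have
\begin{equation}\label{half}
\lambda/2\le A_\rho^k(w\chi_E)(y).
\end{equation}

Assume \eqref{wrh}. By Lemma \ref{lem:iter}(i), for $\rho\le r\le R$ we have
\[
S_r(w^p)(y)\le K^{5p}S_{\sigma r}w(y)^p\le K^{5p}\lambda^p.
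\]
H\"older's inequality in \eqref{half} then gives $A_\rho^k\chi_E(y)\ge(2K^5)^{-p'}$. Apply Proposition \ref{prop:cover} to $w^p\chi_Y$, with $\Lambda=K^{5p}\lambda^p$ and $\theta=(2K^5)^{-p'}$.

Assume \eqref{wainf}, and choose $\theta>0$ with $\phi_4(\theta)<\frac12$ and $\phi_5(\theta)<\frac12$. By \eqref{half} and Lemma \ref{lem:iter}(ii), we have $\lambda/2\le\phi_k(A_\rho^k\chi_E(y))\lambda$. Hence $A_\rho^k\chi_E(y)>\theta$. Apply Proposition \ref{prop:cover} to $w\chi_Y$, with $\Lambda=\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We treat \ref{main-a} and \ref{main-b} together, with $p=1$ in \ref{main-b}. We may assume that $H\ge1$. Put
\[
\varepsilon=2^{-p-2}H^{-1},\qquad q=p+\varepsilon,\qquad I(V)=\int_Vw^p\min\{w,N\}^\varepsilon\dd x,
\]
where $N>0$ is a truncation level. Suppose that \eqref{top} holds for $w$ with $\lambda=\lambda_0>0$, and hence with every larger $\lambda$. Multiply \eqref{level} by $\varepsilon\lambda^{\varepsilon-1}$ and integrate over $\lambda_0<\lambda<N$. The right-hand side becomes at most $H\varepsilon2^{p+1}I(V^{5R})$, so that
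\begin{equation}\label{absorb}
I(V)\le\frac12I(V^{5R})+\lambda_0^\varepsilon\int_Vw^p\dd x.
\end{equation}
This is trivially true also when $N\le\lambda_0$.

Let $B=B(x,r)$ with $2B\Subset\Omega$ and $w_{2B}>0$. Define
\[
\vartheta=(2/3)^{1/n},\qquad t_i=\frac{3-\vartheta^i}2\,r,\qquad R_i=\frac{t_{i+1}-t_i}{5\sigma},\qquad V_i=B(x,t_i).
\]
Then $V_0=B$ and $V_i^{5\sigma R_i}=V_{i+1}\subset\frac32B$. The bound for the kernels shows that \eqref{top} holds on $V_i$, with $R=R_i$, at the level
\[
\lambda_i=(2r/R_i)^nw_{2B}=C(n,\sigma)(3/2)^iw_{2B}.
\]
We iterate \eqref{absorb}. Since $\varepsilon\le1$ and $I(\frac32B)<\infty$, the result is
\[
I(B)\le\sum_{i=0}^\infty2^{-i}\lambda_i^\varepsilon\int_{\frac32B}w^p\dd x\le4\lambda_0^\varepsilon\int_{\frac32B}w^p\dd x.
\]
The last integral is at most a constant times $|B|\,w_{2B}^p$. This is clear if $p=1$. If $p>1$, cover $\frac32B$ by $C(n,\sigma)$ balls of radius $r/(2\sigma)$ centered in $\frac32B$, and use \eqref{wrh}. Letting $N\to\infty$ proves \ref{main-a} and \ref{main-b}.

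For \ref{main-d}, assume that $w_Q>0$. The averages $A_rw$ tend uniformly to $w_Q$ as $r\to\infty$. Thus \eqref{top} holds on all of $\R^n$, with $\lambda_0=2w_Q$, when $R$ is large. Apply \eqref{absorb} to $V=B(0,t)$, divide by $|V|$, and let $t\to\infty$ and then $N\to\infty$. This gives $\fint_Qw^q\le2\lambda_0^\varepsilon\fint_Qw^p$. Finally, \eqref{wrh} on large balls gives $\fint_Qw^p\le K^pw_Q^p$.

For \ref{main-c} we take $\sigma=1$. Suppose that $V^{5R}\Subset\Omega$ and $S_Rf\le\lambda$ on $V$, and take $Y$ and $\rho$ from Lemma \ref{lem:stop}. For $y\in Y$ and $\rho(y)\le r\le R$, Lemma \ref{lem:iter}(iii) gives $S_r((f-\lambda)_+)(y)\le5$. The same lemma and Chebyshev's inequality give $S_{\rho(y)}\chi_E(y)\ge\frac12$ for $E=V^{5R}\cap\{f>\lambda-10\}$. By Proposition \ref{prop:cover}, $\int_V(f-\lambda)_+\dd x\le H|E|$ with an absolute $H$. With $L=10+2H$, it follows that
\begin{equation}\label{jnstep}
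\int_V(f-\lambda)_+\dd x\le\frac12\int_{V^{5R}}(f-\lambda+L)_+\dd x.
\end{equation}

Let $B=B(x,r)$ with $2B\Subset\Omega$, and normalize $f_{2B}=0$. Fix an integer $j\ge1$ and put $R=r/(10j)$. Comparing averages over successively doubled balls gives $|f_{B(z,R)}|\le\lambda^*:=C(n)\log(2j)$ for $z\in\frac32B$. Therefore $S_Rf\le\lambda^*$ on $B(x,r+5iR)$ for $0\le i<j$. Applying \eqref{jnstep} to these $j$ balls in turn yields
\[
\int_B(f-\lambda^*-jL)_+\dd x\le2^{-j}\int_{2B}|f|\dd x\le2^{n-j}|B|.
\]
Since $\lambda^*\le C(n)+j$, we obtain $|B\cap\{f>C(n)+j(L+1)\}|\le2^{n-j}|B|$. The same holds for $-f$, and $|f_B|\le2^n$. This proves \ref{main-c} with $c_1=(\log2)/(L+1)$.
\end{proof}

The following example shows that Theorem \ref{thm:main}\ref{main-a} has no counterpart in the generality of \cite{KKM}.

\begin{example}\label{ex:tree}
Let $1<p<\infty$ and $N\ge4$. Consider a tree whose root, of level $0$, has one child, and whose other vertices have $N$ children each. The edge from a vertex of level $k$ to its parent has length $e_k=(2/3)^k$. Let $X$ be the completion of the vertex set in the path metric. Let $\mu$ give mass $(2N)^{-k}$ to each vertex of level $k$ and no mass to the limit points. Put $w=\Lambda^k$ on level $k$, where $\Lambda^p=2(1-1/N)$. We claim that
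\[
\mu(2B)\le2(2N)^5\mu(B)\quad\text{and}\quad\fint_Bw^p\dd\mu\le96\left(\fint_{2B}w\dd\mu\right)^p
\]
for every ball $B=B(x,r)$, whereas $w\notin L^q(\mu)$ for $q=p(1+4/N)$.

Let $v$ be the vertex of least level $k$ in $B$. It is $x$ or an ancestor of $x$. Put $a=\mu(\{v\})w(v)^p$. The integral of $w^p$ over all children of $v$ is at most $a$, and so is its integral over the whole subtree of any one child. If $k\ge1$, the parent of $v$ is not in $B$, so $r\le d(x,v)+e_k\le3e_k$. Since $e_{k+1}+e_{k+2}>e_k$, the ball then consists of $v$, some of its children, and a part of at most one such subtree. This description is also valid when $k=0$. Hence $\fint_Bw^p\dd\mu\le3\Lambda^{kp}$.

Since $(3/2)^5>6$, all vertices in $2B$ have level at least $k-5$. So $w\ge\Lambda^{k-5}$ almost everywhere on $2B$, and $\mu(2B)\le2(2N)^{5-k}$. The two inequalities follow. Finally, $\Lambda^q\ge2$, and thus $\int_Xw^q\dd\mu\ge N^{-1}\sum_{k\ge1}(\Lambda^q/2)^k=\infty$.

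Consequently, among spaces with doubling constant at most $C_d$, the gain $q-p$ in Gehring's lemma with $K=96$ and $\sigma=2$ is at most $CpC_d^{-1/5}$ for large $C_d$.
\end{example}

\section{A Carleson embedding in place of covering theorems}\label{sec:cover}

Proposition \ref{prop:cover} is the case $h=\chi_E$ of the following theorem.

\begin{theorem}\label{thm:carleson}
Let $f\in L^1(\R^n)$ be nonnegative and vanish outside a measurable set $Y$, and let $\rho\colon Y\to(0,R]$ be measurable. Assume that $S_rf(y)\le\Lambda$ whenever $y\in Y$ and $\rho(y)\le r\le R$. Then, for every nonnegative $h\in L^2(\R^n)$,
\[
\int_YS_{\rho(y)}h(y)\,f(y)\dd y\le C\left(\Lambda\int_Yf\dd y\right)^{\frac12}\|h\|_2 .
\]
\end{theorem}

We may take $\Lambda=1$. The hypothesis survives if $Y$ is replaced by a subset and $f$ by its restriction to it. By monotone convergence, we may therefore assume that $f$ is bounded and that $\rho$ is bounded away from zero. Put $\dd\nu=f\dd y$ and
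\[
r_k=2^{-k}R,\qquad T_k=A_{r_k},\qquad Y_k=\{r_{k+1}<\rho\le r_k\},\qquad f_k=f\chi_{Y_k},\qquad\nu_k=\nu(Y_k)
\]
for $k\ge0$. Only finitely many $Y_k$ are nonempty. The bound for $A_r^4f$ is used in the first lemma, and the bound for $A_r^5f$ in the second.

\begin{lemma}\label{lem:onescale}
Let $0<r\le R$, and let $Z\subset\{\rho\le r\}$ be measurable. Then
\[
\|A_r^2(f\chi_Z)\|_2\le\nu(Z)^{1/2},\qquad\text{and}\qquad\int_Z|A_r^2g|\dd\nu\le\nu(Z)^{1/2}\|g\|_2\quad\text{for all }g\in L^2(\R^n).
\]
\end{lemma}
\begin{proof}
Since $A_r^4f\le1$ on $Z$, we have $\|A_r^2(f\chi_Z)\|_2^2=\int_ZA_r^4(f\chi_Z)\dd\nu\le\nu(Z)$. For the second claim, the integral is at most $\int A_r^2(f\chi_Z)|g|\dd y$, and we apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:overlap}
We have $\bigl\|\sum_kT_k^5f_k\bigr\|_2^2\le C\nu(Y)$.
\end{lemma}
\begin{proof}
The left-hand side is at most $2\sum_{k\le j}\langle T_k^5f_k,T_j^5f_j\rangle$. As the operators commute and are self-adjoint,
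\begin{equation}\label{split}
\langle T_k^5f_k,T_j^5f_j\rangle=\langle f_k,T_k^5f_j\rangle+\bigl\langle T_k(T_j^5-I)\,T_k^2f_k,\;T_k^2f_j\bigr\rangle .
\end{equation}
In the first term we sum over $j$ before estimating. The sets $Y_j$ are disjoint and $T_k^5f\le1$ on $Y_k$, so
\[
\sum_k\sum_{j\ge k}\langle f_k,T_k^5f_j\rangle\le\sum_k\int_{Y_k}T_k^5f\dd\nu\le\nu(Y).
\]
By Lemma \ref{lem:fourier}, the operator $T_k(T_j^5-I)$ has norm at most $C2^{k-j}$ on $L^2(\R^n)$. For $j\ge k$, both $Y_k$ and $Y_j$ lie in $\{\rho\le r_k\}$. Lemma \ref{lem:onescale} thus bounds the last term in \eqref{split} by $C2^{k-j}\nu_k^{1/2}\nu_j^{1/2}$. The sum of these numbers over $k\le j$ is at most $C\nu(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:carleson}]
For $a\in\{4,5\}$ define $h_k$ and $h_{a,r}$ by their Fourier transforms
\[
\widehat{h_k}=m_{r_k}^2(1-m_{r_k})\,\widehat h,\qquad\widehat{h_{a,r}}=a\,m_r^{a-3}\,\dot m_r\,\widehat h .
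\]
Since $a-3\ge1$, Lemma \ref{lem:fourier} and Plancherel's theorem give
\begin{equation}\label{square}
\sum_k\|h_k\|_2^2+\sum_{a=4}^5\int_0^\infty\|h_{a,r}\|_2^2\frac{\dd r}r\le C\|h\|_2^2 .
\end{equation}
Moreover, $T_k^4h-T_k^5h=T_k^2h_k$, and
\[
A_t^ah(y)-A_s^ah(y)=\int_s^tA_r^2h_{a,r}(y)\frac{\dd r}r
\]
for all $y$ and $0<s<t$. The last identity follows from Fourier inversion and Fubini's theorem, because $\|m_r\|_2=|B(0,r)|^{-1/2}$ and $\dot m_r$ is bounded. Hence, for $y\in Y_k$,
\begin{equation}\label{three}
S_{\rho(y)}h(y)\le T_k^5h(y)+|T_k^2h_k(y)|+\sum_{a=4}^5\int_{\rho(y)}^{r_k}|A_r^2h_{a,r}(y)|\frac{\dd r}r .
\end{equation}

We integrate \eqref{three} over $Y_k$ with respect to $\nu$ and sum over $k$. By Lemma \ref{lem:overlap}, the first term contributes
\[
\Bigl\langle\sum_kT_k^5f_k,\,h\Bigr\rangle\le C\nu(Y)^{1/2}\|h\|_2 .
\]
For the other terms we use Lemma \ref{lem:onescale}, with $Z=Y_k$ and with $Z=Y_k\cap\{\rho\le r\}$ respectively. They contribute at most
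\[
\sum_k\nu_k^{1/2}\left(\|h_k\|_2+\sum_{a=4}^5\int_{r_{k+1}}^{r_k}\|h_{a,r}\|_2\frac{\dd r}r\right).
\]
By the Cauchy--Schwarz inequality and \eqref{square}, this is at most $C\nu(Y)^{1/2}\|h\|_2$.
\end{proof}

\section{Euclidean balls and the growth of the constants}\label{sec:euclid}

In this section the norm is Euclidean and $\Omega=\R^n$. Let $J_n$ be the best constant in \eqref{jn}. Let $\Gamma_n(p,q,K)$ be the supremum of $(\fint_Bw^q\dd x)^{1/q}/w_B$ over all balls $B$ and all nonzero weights that satisfy \eqref{rh} on every ball.

\begin{theorem}\label{thm:euclid}
There is an absolute constant $K_0$ for which the following holds.
\begin{enumerate}[label=\normalfont(\alph*)]
\item Let $1<p<\infty$ and $K\ge K_0$. There are $q_0>p$ and $C_0$, depending only on $p$ and $K$, such that for all $n$ and all $p<q\le q_0$,
\[
c\,n^{\frac12\left(\frac1p-\frac1q\right)}\le\Gamma_n(p,q,K)\le C_0\,n^{C_0\left(\frac1p-\frac1q\right)}.
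\]
\item For all $n\ge16$,
\[
c\,\frac{\log n}{\log\log n}\le J_n\le C\,\frac{\log n}{\log\log n}.
\]
\end{enumerate}
\end{theorem}

The upper bounds pass through the heat kernel, as in \cite{SZ}. The new point is that going from balls to Gaussians loses nothing. Let $P_t$ be convolution with the centered Gaussian density $\gamma_t$ of covariance $tI$. Let $\beta_r$ be the kernel of $A_r$, and let $\omega_n$ be the volume of the unit ball. Recall that $\omega_{n-1}\le C\sqrt n\,\omega_n$. Stirling's formula gives
\begin{equation}\label{stirling}
\beta_r\le C\sqrt n\,\gamma_{r^2/n},
\end{equation}
a comparison of the kind used by Stein and Str\"omberg \cite{SS}.

\begin{lemma}\label{lem:gauss}
Let $x\in\R^n$ and $t>0$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item If $\|f\|_{\BMO(\R^n)}\le1$, then $P_t(|f-P_tf(x)|)(x)\le C_1$ with an absolute constant $C_1$.
\item If $w$ satisfies \eqref{rh} and $n\ge n_0(p,K)$, then $P_t(w^p)(x)^{1/p}\le K_1P_tw(x)<\infty$, where $K_1=K_1(p,K)$.
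\end{enumerate}
\end{lemma}
\begin{proof}
Take $x=0$. Put $\kappa_{r,s}=\beta_r*\beta_s$, and write $f_\kappa=\int f\kappa\dd y$ for such a kernel $\kappa$.

We first express $\gamma_t$ through these kernels. By the layer cake formula, $\gamma_1=\E\beta_\varrho$, where the random radius $\varrho$ has density proportional to $r^{n+1}e^{-r^2/2}$. The variable $u=\log(\varrho/\sqrt{n+2})$ has density proportional to $\exp(-\frac{n+2}2(e^{2u}-1-2u))$. Hence $\sqrt n\,|u|$ has density at most $C\exp(-c\min\{z^2,\sqrt n\,z\})$ at $z>0$. Let $u_1,u_2$ be independent copies of $u$, and put $Z=\sqrt n(|u_1|+|u_2|)$. Then
\begin{equation}\label{moments}
\E Z\le C,\qquad\text{and}\qquad\E e^{LZ}\le C(L)\quad\text{if }\sqrt n\ge CL .
\end{equation}
With $r_0=\sqrt{t(n+2)/2}$ and $r_i=r_0e^{u_i}$, we have $\gamma_t=\gamma_{t/2}*\gamma_{t/2}=\E\kappa_{r_1,r_2}$.

Next we connect $\kappa_{r_1,r_2}$ to $\kappa_0=\kappa_{r_0,r_0}$. Since $\|\beta_s(\cdot-z)-\beta_s\|_1\le C\sqrt n\,|z|/s$, we have
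\[
\|\kappa_{r,s}-\kappa_{r',s}\|_1\le C\sqrt n\,|r-r'|/s.
\]
Increase the smaller of $r_1,r_2$ until the two are equal, and then move both together to $r_0$. For $0<\eta\le1$, this gives a chain of kernels $\kappa_{r,s}$ with at most $2+CZ/\eta$ steps, in which consecutive kernels $\kappa,\kappa'$ satisfy $\|\kappa-\kappa'\|_1\le\eta$.

(i) Take $\eta=1$, so that $\int\min\{\kappa,\kappa'\}\dd y\ge\frac12$. Lemma \ref{lem:iter}(iii) gives $\int|f-f_\kappa|\kappa\dd y\le2$, and likewise for $\kappa'$. Hence $|f_\kappa-f_{\kappa'}|\le8$. Therefore $P_t(|f-f_{\kappa_0}|)(0)\le2+C\,\E(1+Z)\le C$, and the claim follows.

(ii) Take $\eta=(2K^2)^{-p'}$. By H\"older's inequality and Lemma \ref{lem:iter}(i),
\[
w_\kappa-w_{\kappa'}\le\int w\,(\kappa-\kappa')_+\dd y\le K^2\eta^{1/p'}w_\kappa=\tfrac12w_\kappa .
\]
Thus $w_\kappa\le2w_{\kappa'}$, and the roles of $\kappa$ and $\kappa'$ may be exchanged. It follows that
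\[
e^{-L(1+Z)}w_{\kappa_0}\le w_{\kappa_{r_1,r_2}}\le e^{L(1+Z)}w_{\kappa_0}
\]
with $L=L(p,K)$. By Lemma \ref{lem:iter}(i) and \eqref{moments}, we obtain $P_t(w^p)(0)\le K^{2p}\E w_{\kappa_{r_1,r_2}}^p\le C(p,K)w_{\kappa_0}^p$ for large $n$. By Jensen's inequality, $P_tw(0)\ge c(p,K)w_{\kappa_0}$.
\end{proof}

\begin{propo}
The upper bounds in Theorem \ref{thm:euclid} hold.
\end{propo}
\begin{proof}
Let $B=B(x,r)$ and $T=r^2/n$. Let $(X_s)$ be a Brownian motion started at $x$, with filtration $(\F_s)$. By the strong Markov property, $\E[g(X_T)\,|\,\F_\tau]=P_{T-\tau}g(X_\tau)$ for stopping times $\tau\le T$. We use the standard stopping arguments for continuous martingales, see \cite{Ka}. Hitting times are set to $\infty$ if the level is not reached by time $T$.

(a) First let $n\ge n_0(p,K)$. Normalize $P_Tw(x)=1$, and let $M_s=\E[w(X_T)\,|\,\F_s]$. This martingale is continuous, and $\E[M_T^p\,|\,\F_\tau]\le K_1^pM_\tau^p$ by Lemma \ref{lem:gauss}. Put $\theta=(2K_1)^{-p'}$.

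Let $\tau$ be the hitting time of a level $\lambda\ge1$. H\"older's inequality gives $\PP(M_T>\lambda/2\,|\,\F_\tau)\ge\theta$ on $\{\tau\le T\}$. Hence
\[
\E[M_T^p;\,M_T>\lambda]\le K_1^p\lambda^p\,\PP(\tau\le T)\le\theta^{-1}K_1^p\lambda^p\,\PP(M_T>\lambda/2).
\]
Integrating as in \eqref{absorb}, we get $\E M_T^{q_0}\le2K_1^p$ for some $q_0=q_0(p,K)>p$. By \eqref{stirling}, it follows that $\fint_Bw^{q_0}\dd y\le CK_1^p\sqrt n$.

Now let $\tau_k$ be the hitting time of $2^{-k}$. On $\{\tau_k\le T\}$, optional stopping and H\"older's inequality give
\[
2^{-k}\le2^{-k-1}+K_12^{-k}\,\PP(\tau_{k+1}=\infty\,|\,\F_{\tau_k})^{1/p'}.
\]
Thus $\PP(M_T<2^{-k})\le(1-\theta)^k$, and \eqref{stirling} gives $|B\cap\{w<2^{-k}\}|\le C\sqrt n(1-\theta)^k|B|$. Choosing $k$ so that the right-hand side is at most $|B|/2$, we find $w_B\ge(2n)^{-C(p,K)}$.

We have shown that $\Gamma_n(p,q_0,K)\le(2n)^{C(p,K)}$. For $n<n_0$ the same follows, after decreasing $q_0$, from Theorem \ref{thm:main}\ref{main-a} and the classical fact that \eqref{rh} implies $w_{2B}\le C(n,p,K)w_B$. H\"older's inequality between the exponents $p$ and $q_0$ completes the proof.

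(b) Let $M_s=\E[f(X_T)\,|\,\F_s]$, and let $\tau_k$ be the first time at which $|M_s-M_0|=2kC_1$. By Lemma \ref{lem:gauss}, on $\{\tau_k\le T\}$ we have
\[
2C_1\PP(\tau_{k+1}\le T\,|\,\F_{\tau_k})\le\E\bigl[|M_T-M_{\tau_k}|\,\big|\,\F_{\tau_k}\bigr]\le C_1 .
\]
So $\PP(\tau_k\le T)\le2^{-k}$, and \eqref{stirling} gives $|B\cap\{|f-M_0|>\lambda\}|\le C\sqrt n\,e^{-c\lambda}|B|$. In particular, $|f_B-M_0|\le C\log n$.

Put $\psi(\lambda)=|B\cap\{|f-f_B|>\lambda\}|/|B|$. Then $\int_0^\infty\psi\dd\lambda\le1$, and there are absolute constants $c_2,C_2$ such that $\psi(\lambda)\le e^{-c_2\lambda}$ for $\lambda\ge C_2\log n$. For $J\ge2/c_2$ it follows that
\[
\fint_Be^{|f-f_B|/J}\dd y=1+\frac1J\int_0^\infty e^{\lambda/J}\psi(\lambda)\dd\lambda\le1+\frac{e^{C_2(\log n)/J}}J+\frac2{c_2J}.
\]
Take $J=C_3\log n/\log\log n$ with $C_3\ge2C_2$. The exponential is then at most $\sqrt{\log n}$, while $J\ge C_3\sqrt{\log n}$. The right-hand side is at most $2$ when $C_3$ is large.
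\end{proof}

For the lower bounds we use functions of the two variables
\[
g_1(x)=x_1,\qquad g_2(x)=\tfrac12(|x|^2-1).
\]
A small ball spreads $g_1$ and $g_2$ by comparable amounts. The unit ball spreads $g_1$ by $n^{-1/2}$ and $g_2$ by only $n^{-1}$. The next lemma makes this precise. For a fixed $a\ge0$, put
\[
D_1=\max\{|g_1|-a,|g_2|\},\qquad D_2=\max\{|g_1|,|g_2|\}.
\]

\begin{lemma}\label{lem:geometry}
Let $n\ge3$ and $B=B(z,r)$. Let $\PP$ and $\E$ refer to the normalized measure on $B$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item If $r\ge\frac14$ and $0<u,v\le\frac1{10}$, then $\PP(|g_1|<v,\,|g_2|<u)\le Cv\sqrt n\min\{1,nu\}$.
\item If $B=B(0,1)$ and $0<v\le n^{-1/2}$, then $\PP(|g_1|<v,\,|g_2|<1/n)\ge cv\sqrt n$.
\item Let $r<\frac14$, and assume that $B$ meets $\{D_2<\frac1{10}\}$. For $j\in\{1,2\}$ there is a number $M>0$ such that $\E D_j\le CM$ and $\PP(D_j<u)\le C(u/M)^{7j/8}$ for all $u>0$.
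\end{enumerate}
\end{lemma}
\begin{proof}
Write $x=(x_1,x')$.

(i) First, $\PP(|g_1|<v)\le2v\,\omega_{n-1}/(\omega_nr)\le Cv\sqrt n$. Next, for fixed $|x_1|<v$, the condition $|g_2|<u$ confines $|x'|$ to an interval of length at most $3u$. The corresponding slice of $B$ is a ball in $\R^{n-1}$ of radius at most $r$. The part of any sphere inside this slice has area at most $(n-1)\omega_{n-1}r^{n-2}$, because surface area is monotone under inclusion of convex bodies. So the probability is also at most $6uv\,n\,\omega_{n-1}/(\omega_nr^2)\le Cuvn^{3/2}$.

(ii) The variables $|x|$ and $x/|x|$ are independent. We have $\PP(|x|>1-1/n)\ge\frac12$ and $\PP(|x_1|<v|x|)\ge cv\sqrt n$.

(iii) Put $\delta=r/\sqrt n$. The assumption implies that $|z|<2$ and $|z'|>\frac35$. Hence the derivative of $g_2$ in the direction $(0,z')/|z'|$ is at least $\frac13$ on $B$. Every line in this direction meets $B\cap\{|g_2|<u\}$ in a set of length at most $6u$. Integrating in the remaining variables, one of which is $x_1$, gives
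\begin{equation}\label{smallball}
\PP(D_j<u)\le(Cu)^j\,\frac{\omega_{n-j}}{\omega_nr^j}\le C\left(\frac u\delta\right)^j .
\end{equation}
Write $x=z+r\xi$ with $|\xi|<1$. Then
\[
g_1=z_1+r\xi_1,\qquad g_2=\tfrac12(|z|^2+r^2-1)+rz\cdot\xi-\tfrac12r^2(1-|\xi|^2).
\]
The $L^{14}(\PP)$ norms of $\xi_1$, $z\cdot\xi$ and $1-|\xi|^2$ are at most $Cn^{-1/2}$. Since $D_j$ is a nonnegative Lipschitz function of $(g_1,g_2)$, there is a number $d\ge0$ with $\|D_j-d\|_{L^{14}(\PP)}\le C\delta$.

Take $M=d+\delta$, so that $\E D_j\le CM$. If $d\le\delta$, the claimed bound follows from \eqref{smallball}. If $d>\delta$ and $u\ge d/2$, it is trivial. If $d>\delta$ and $u<d/2$, Chebyshev's inequality gives $\PP(D_j<u)\le C(\delta/d)^{7j}$. The geometric mean of this bound and \eqref{smallball}, with weights $\frac18$ and $\frac78$, is $C(u/d)^{7j/8}$.
\end{proof}

\begin{propo}
The lower bounds in Theorem \ref{thm:euclid} hold.
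\end{propo}
\begin{proof}
Since $\Gamma_n\ge1$ and $J_n\ge1$, we may assume that $n$ is larger than a suitable absolute constant. We keep the notation of Lemma \ref{lem:geometry}.

(a) Let $b=n^{-2/3}$ and
\[
w=\max\left\{1,(b/D_2)^{3/(2p)}\right\}.
\]
On any ball,
\[
\E w^p=1+\frac32\,b^{3/2}\int_0^b\PP(D_2<u)\,u^{-5/2}\dd u .
\]
If $r\ge\frac14$, Lemma \ref{lem:geometry}(i) bounds the integral by $Cn$. Hence $\E w^p\le C$, while $\E w\ge1$. If $r<\frac14$, then either $w=1$ on $B$ or Lemma \ref{lem:geometry}(iii) applies. In the latter case $\E w^p\le1+C(b/M)^{3/2}$. Since $w$ is a convex nonincreasing function of $D_2$, Jensen's inequality gives $(\E w)^p\ge\max\{1,c(b/M)^{3/2}\}$. Thus $w$ satisfies \eqref{rh} on every ball with an absolute constant $K_0$.

On the unit ball $\E w\le C$. By Lemma \ref{lem:geometry}(ii), the event $D_2<1/n$ has probability at least $cn^{-1/2}$, and $w\ge n^{1/(2p)}$ on it. Therefore $(\E w^q)^{1/q}\ge c\,n^{\frac1{2p}-\frac1{2q}}$.

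(b) Let $a=1/(\sqrt n\log n)$ and
\[
f=\max\{0,\log(a/D_1)\}.
\]
If $r\ge\frac14$, Lemma \ref{lem:geometry}(i) with $v=2a$ gives
\[
\E f=\int_0^a\PP(D_1<u)\frac{\dd u}u\le Ca\sqrt n\,(1+\log(an))\le C .
\]
If $r<\frac14$, then either $f=0$ on $B$ or Lemma \ref{lem:geometry}(iii) applies. In the latter case
\[
\E\bigl|f-\max\{0,\log(a/M)\}\bigr|\le\E|\log(D_1/M)|\le C.
\]
Hence $\|f\|_{\BMO(\R^n)}\le C$.

On the unit ball $\E f\le C$. By Lemma \ref{lem:geometry}(ii) with $v=a$, we have $f\ge\log(an)\ge\frac14\log n$ with probability at least $c/\log n$. Inequality \eqref{jn} therefore implies
\[
\frac c{\log n}\exp\left(\frac{c\log n}{J_n}\right)\le2,
\]
and so $J_n\ge c\log n/\log\log n$.
\end{proof}

We remark that the weight in the last proof has average at most $C$ on every ball of radius at least $\frac14$. Consequently, no enlargement of the ball on the right-hand side can make the constant in Theorem \ref{thm:main}\ref{main-a} independent of $n$. We have not determined how the best constants grow for other norms, or for $\sigma>1$.

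\begin{thebibliography}{99}

\bibitem{AHT} T. C. Anderson, T. Hyt\"onen and O. Tapiola, \emph{Weak $A_\infty$ weights and weak reverse H\"older property in a space of homogeneous type}, J. Geom. Anal. 27 (2017), 95--119.

\bibitem{BB} A. Bj\"orn and J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, European Mathematical Society, Z\"urich, 2011.

\bibitem{Bo} J. Bourgain, \emph{On high dimensional maximal functions associated to convex bodies}, Amer. J. Math. 108 (1986), 1467--1476.

\bibitem{Ca} A. Carbery, \emph{An almost-orthogonality principle with applications to maximal functions associated to convex bodies}, Bull. Amer. Math. Soc. 14 (1986), 269--273.

\bibitem{CF} A. C\'ordoba and R. Fefferman, \emph{A geometric proof of the strong maximal theorem}, Ann. of Math. 102 (1975), 95--100.

\bibitem{CSS} M. Cwikel, Y. Sagher and P. Shvartsman, \emph{A new look at the John--Nirenberg and John--Str\"omberg theorems for BMO}, J. Funct. Anal. 263 (2012), 129--166.

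\bibitem{Ge} F. W. Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. 130 (1973), 265--277.

\bibitem{GM} M. Giaquinta and G. Modica, \emph{Regularity results for some classes of higher order non linear elliptic systems}, J. Reine Angew. Math. 311/312 (1979), 145--169.

\bibitem{HPR} T. Hyt\"onen, C. P\'erez and E. Rela, \emph{Sharp reverse H\"older property for $A_\infty$ weights on spaces of homogeneous type}, J. Funct. Anal. 263 (2012), 3883--3899.

\bibitem{JN} F. John and L. Nirenberg, \emph{On functions of bounded mean oscillation}, Comm. Pure Appl. Math. 14 (1961), 415--426.

\bibitem{Ka} N. Kazamaki, \emph{Continuous exponential martingales and BMO}, Lecture Notes in Math. 1579, Springer, 1994.

\bibitem{Ki} J. Kinnunen, \emph{Sharp results on reverse H\"older inequalities}, Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes 95 (1994).

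\bibitem{KKM} J. Kinnunen, E.-K. Kurki and C. Mudarra, \emph{Characterizations of weak reverse H\"older inequalities on metric measure spaces}, Math. Z. 301 (2022), 2269--2290.

\bibitem{LPR} T. Luque, C. P\'erez and E. Rela, \emph{Reverse H\"older property for strong weights and general measures}, J. Geom. Anal. 27 (2017), 162--182.

\bibitem{ME} N. G. Meyers and A. Elcrat, \emph{Some results on regularity for solutions of non-linear elliptic systems and quasi-regular functions}, Duke Math. J. 42 (1975), 121--136.

\bibitem{Pr} M. Prats, \emph{Weak reverse H\"older inequalities for doubling measures}, arXiv:2610.05320.

\bibitem{SZ} L. Slavin and P. Zatitskii, \emph{Dimension-free estimates for semigroup BMO and $A_p$}, arXiv preprint, 2019.

\bibitem{Sp} E. Spadaro, \emph{Nondoubling $A_\infty$ weights}, Adv. Calc. Var. 5 (2012), 345--354.

\bibitem{SS} E. M. Stein and J.-O. Str\"omberg, \emph{Behavior of maximal functions in $\R^n$ for large $n$}, Ark. Mat. 21 (1983), 259--269.

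\bibitem{Wi} I. Wik, \emph{On John and Nirenberg's theorem}, Ark. Mat. 28 (1990), 193--200.

\end{thebibliography}

\end{document}
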